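# Hecke operators on $\mathrm{Bun}_G$ are $t$-exact at generic parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any connected reductive group over a $p$-adic field. We prove that the Hecke operators of Fargues and Scholze, with $\overline{\mathbb Q}_\ell$-coefficients, are perverse $t$-exact at every generic $L$-parameter, as conjectured by Hansen and by Hamann–Lee. Consequently, the cohomology of every basic local shtuka space lies in the middle degree at supercuspidal parameters and vanishes above it at generic parameters. We also show that a supercuspidal representation with generic parameter has a supercuspidal parameter.

## 1. Introduction

Let $E/\mathbb Q_p$ be finite, $G/E$ connected reductive, and $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$. Fix an isomorphism $\Lambda\cong\mathbb C$. The parameter of a representation always means its semisimple Fargues–Scholze parameter [FS].

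A semisimple parameter $\varphi$ is *generic* if $H^2(W_E,\operatorname{ad}\varphi)=0$; equivalently, $L(s,\operatorname{ad}\varphi)$ is regular at $s=1$. It is *supercuspidal* if it factors through no proper Levi subgroup of ${}^LG$. Supercuspidal parameters and bounded parameters are generic.

Nguyen [Ng], building on Boyer [Boy], computed in each degree the cohomology of the Rapoport–Zink spaces that differ from the Lubin–Tate tower by a central modification. There, only non-generic parameters occur outside the middle degree. We study the corresponding question for arbitrary groups and cocharacters.

Write $D(\mathrm{Bun}_G,\Lambda)_\varphi$ for the subcategory on which all excursion operators not vanishing at $\varphi$ act invertibly.

**Theorem A.** *If $\varphi$ is generic, then for every $V\in\operatorname{Rep}\hat G$ the Hecke operator $T_V$ is perverse $t$-exact on $D(\mathrm{Bun}_G,\Lambda)_\varphi$.*

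This proves [Ha2, Conjecture 2.4.1] and, in characteristic zero, the exactness assertion of [HL, Conjecture 6.4].

For basic $b\in B(G,\mu)$ and compact open $K\subset G(E)$, put
$$H^j_K=H^j_c(\mathrm{Sht}(G,b,\mu)_{K,\mathbb C_p},\mathrm{IC}_\mu).$$
For minuscule $\mu$, this is $H_c^{d+j}$ of the local Shimura variety of dimension $d$, up to a twist.

**Theorem B.** *For all such $(G,b,\mu,K)$:*

1. *If $j>0$, no irreducible $G_b(E)$-subquotient of $H^j_K$ has generic parameter.*
2. *If $j\ne0$, none has supercuspidal parameter. If $\rho$ has supercuspidal parameter, the complex $R\Gamma(G,b,\mu)[\rho]$ of [HKW] is concentrated in degree $0$.*

**Theorem C.** *An irreducible representation of $G(E)$ with generic parameter is supercuspidal if and only if its parameter is supercuspidal.*

### Previous results

- For all $G$, Hansen–Kaletha–Weinstein [HKW] control the alternating sum of the cohomology.
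- Hansen [Ha1] proved concentration in the middle degree at supercuspidal parameters for local Shimura varieties that uniformize suitable global ones. Anschütz–Le Bras [ALB] treat $\mathrm{GL}_n$. Results for classical groups [BMHN, DvHKZ, SW] use global methods and endoscopic classification.
- Exactness was known for certain toral parameters of certain groups [HL], and for $\mathrm{GL}_n$ at parameters of Langlands–Shahidi type [Zou].
- For unramified parameters, Yang–Zhu [YZ] prove a version on the stack of isocrystals. The version on $\mathrm{Bun}_G$ in [GHILZ, Theorem 12.6.2] is conditional.
- Castro [Ca] proves exactness on ULA objects at generic parameters under four assumptions. These are agreement with the classical local Langlands correspondence, the expected description at generous parameters of all Levi subgroups, compatibility of the Langlands functor with Eisenstein series, and its full faithfulness.

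Theorems A–C assume no conjecture and put no restriction on $G$, $p$, $\mu$ or ramification. Theorem C gives, over the generic locus, the description of cuspidal sheaves conjectured in [HHS, §1.3] and by Takaya. We do not treat torsion coefficients, and we do not compare Fargues–Scholze parameters with classical ones.

### Method

For bounded $\varphi$, Verdier duality composed with complex conjugation fixes every simple perverse sheaf. This makes any failure of exactness double when $V$ is replaced by $V\otimes V$ (§7). Against this we prove a bound on cohomological degrees that is independent of $V$ (§§5–6).

The bound comes from a commutator relation (§3), which lets vector fields on the stack of parameters act on sheaves on $\mathrm{Bun}_G$. The relation turns Ext groups into Harish-Chandra bimodules for the centralizer of $\varphi$. It also lets us pass from generic parameters to bounded ones.

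The relation is akin to the commutator relations of Liu–Wang [LW], and its interpretation follows Beraldo [Be]. The filtration in Lemma 6.2 goes back to Braverman–Gaitsgory [BG]; in this setting see [Ham] and the announcement in [HHS]. Færgeman–Raskin [FR] prove an analogue of Theorem A for algebraic curves by a different method.

## 2. Framework

### 2.1 Realizations

Let $k=\overline{\mathbb F}_p$, and let $D_{\rm mot}$ denote the motivic sheaves of [S1, S2] with $\Lambda$-coefficients. Thus $D_{\rm mot}(k)$ is Voevodsky's category.

A *realization* is a $\Lambda$-linear, colimit-preserving, symmetric monoidal functor $\omega:D_{\rm mot}(k)\to D(\Lambda)$. It gives a six-functor formalism
$$D_\omega(X)=D_{\rm mot}(X)\otimes_{D_{\rm mot}(k)}D(\Lambda).$$
For the $\ell$-adic realization $\omega_\ell$, this is the formalism used in [HHS], and on $\mathrm{Bun}_G$ it gives the category of [FS]. It is not known that $\omega_\ell$ commutes with complex conjugation, so we also use a second realization.

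**Lemma 2.1.** *There is a realization $\omega_{\rm num}$, sending $\Lambda(1)$ to a line in degree $0$, with the following properties.*

(a) *It commutes with complex conjugation.*

(b) *For compact $N$ and all $j$, $\dim H^j\omega_\ell(N)\le\dim H^j\omega_{\rm num}(N)$.*

(c) *For every small v-stack $Y$, the unit of $D_{\omega_{\rm num}}(Y)$ has no cohomology in negative degrees.*

*Proof.* Numerical motives over $k$ form a semisimple category [Ja], graded by the Künneth projectors [KM], and Tannakian after the usual change of signs. This category is countably generated, so it has a fibre functor over $\Lambda$, unique up to isomorphism. We obtain a symmetric monoidal functor from Chow motives to graded vector spaces.

Compose it with the weight complex functor $D_{\rm mot}(k)^c\to K^b(\mathrm{Chow})$, which is symmetric monoidal [Bon, Ao]. Totalize and extend by colimits. This defines $\omega_{\rm num}$. Uniqueness of the fibre functor gives (a).

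For (b), pass to motives modulo $\ell$-adic homological equivalence. Their Hom spaces are finite-dimensional, and numerically trivial endomorphisms form a nilpotent ideal [Ja]. So a map between indecomposable objects is either numerically trivial or invertible.

Cancelling invertible components, we may replace the weight complex of $N$ by a homotopy equivalent complex $N^\bullet$ with numerically trivial differentials. Then
$$\dim H^j\omega_{\rm num}(N)=\sum_i\dim H^{j-i}\omega_\ell(N^i),$$
because in both realizations the dimension of a Künneth component is determined by its categorical rank. The weight spectral sequence depends only on the homotopy type of $N^\bullet$ at the $E_2$-page. It bounds $\dim H^j\omega_\ell(N)$ by this sum.

For (c), let $\Omega\in D_{\rm mot}(k)$ be the image of $\Lambda$ under the right adjoint of $\omega_{\rm num}$. We must show $R\Gamma(Y,\Omega)\in D^{\ge0}$.

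This holds for smooth projective $k$-varieties by construction. Gysin triangles and alterations extend it to all smooth varieties, and hence to all fields $\kappa/k$. For an algebraically closed nonarchimedean field $C/k$ with residue field $\kappa$, the description of motives over $C$ in [AGV, BGV, S1] gives
$$R\Gamma(C,\Omega)=\bigoplus_{i\ge0}\textstyle\bigwedge^i|C^\times|\otimes_{\mathbb Q}R\Gamma(\kappa,\Omega(-i))[-i]\in D^{\ge0}.$$
Thus the finitary arc-sheaf underlying $\Omega$ has geometric stalks in $D^{\ge0}$. Its sections on any $Y$ then lie in $D^{\ge0}$. ∎

### 2.2 Results quoted

Let $\omega$ be either realization, and put $\mathcal C=D_\omega(\mathrm{Bun}_G)$. We use the following facts from [FS], whose motivic forms are in [S2]. Normalizations follow [Ha2, §§1.1–1.2] and [HI]. We use a finite form of ${}^LG$ and the positive square root of $p$.

**(F1) Strata.** For $b\in B(G)$ there are renormalized functors
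$$i_{b\sharp}\dashv i_b^*\dashv i_{b*},\qquad i_{b!}\dashv i_b^!$$
between $D(G_b(E))$ and $\mathcal C$. Here $i_{b!}\rho$ is the extension by zero of $\rho\otimes\delta_b^{-1/2}[-\langle2\rho_G,\nu_b\rangle]$. The three pushforwards are fully faithful.

An object is compact if and only if it has finitely many nonzero stalks, all compact. The objects $i_{b\sharp}\Pi$, with $\Pi$ finitely generated and projective, are compact generators. Verdier duality $\mathbb D$ is an involution on objects with admissible stalks. It exchanges $i_b^*$ and $i_b^!$, compatibly with smooth duality.

The perverse $t$-structure is given by
$$\mathcal C^{\le0}=\{A:i_b^*A\in D^{\le0}\ \forall b\},\qquad \mathcal C^{\ge0}=\{A:i_b^!A\in D^{\ge0}\ \forall b\}.$$
The $i_{b!}\Pi$ generate $\mathcal C^{\le0}$ under colimits and extensions.

**(F2) Hecke operators.** The functor $T_V$ has $T_{V^*}$ as left and right adjoint. It preserves compactness and admissibility, and commutes with $\mathbb D$. It relates each stratum to finitely many others, changing $\langle2\rho_G,\nu_b\rangle$ by a bounded amount. For irreducible $V$, it translates $\pi_0\mathrm{Bun}_G=X^*(Z(\hat G)^{W_E})$ according to the central character of $V$.

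For $V\in\operatorname{Rep}({}^LG)^I$, the sheaf $T_VA$ on $\mathrm{Bun}_G\times(\mathrm{Div}^1)^I$ is an object of $\mathcal C$ with an action of $I$ copies of the Weil–Deligne group. In particular $W^I$ acts, where $W\subset W_E$ is the usual dense discrete subgroup. Pushforward along a factor $\mathrm{Div}^1$ is group cohomology.

**(F3) Spectral action.** Let $Z=Z^1(W_E,\hat G)$ and $R=\mathcal O(Z)^{\hat G}$. There is an action $\star$ of $\operatorname{Perf}(Z/\hat G)$ on $\mathcal C$ that extends the Hecke operators with their $W^I$-actions.

**(F4) Parameters.** The resulting map from $R$ to the Bernstein centre of $G_b(E)$ is independent of $\omega$. For irreducible $\rho$, the ring $R$ acts on $i_{b!}\rho$ through the parameter of $\rho$ composed with ${}^LG_b\to{}^LG$. We call $i_{b!}\rho$ a *standard object* with this parameter.

Parameters are compatible with parabolic induction, twisting and central characters. Each component of the Bernstein centre is finite over $R$ [DHKM]. Hence $\operatorname{Ext}^*(A,B)$ is a finite $R$-module for compact $A,B$.

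**(F5) Change of group.** For basic $b$ we have $\mathrm{Bun}_G\cong\mathrm{Bun}_{G_b}$, compatibly with all of the above.

Let $G'\subset G$ be connected and contain $G_{\rm der}$. Pullback to $\mathrm{Bun}_{G'}$ commutes with $T_V$ for $V\in\operatorname{Rep}\hat G'$. An irreducible representation restricts to a finite sum of irreducibles, whose parameter is the image of the original one.

Twisting by an unramified character pulled back from a split torus quotient of $G$ is $t$-exact and commutes with each $T_V$.

**(F6) Satake sheaves.** The kernels $S_V$ on the local Hecke stacks are universally locally acyclic (ULA) and relatively perverse. They are compatible with convolution $*$, fusion and constant terms.

They are also mixed Tate along Schubert cells and partial diagonals. Rational mixed Tate motives over $k$ are graded vector spaces, and both realizations simply forget the grading. By excision, the Ext groups in §3 are therefore independent of $\omega$ and can be computed in the étale theory.

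### 2.3 The amplitude

Let $\mathcal C_\varphi$ be the localization of $\mathcal C$ at the maximal ideal $\mathfrak m_\varphi\subset R$. Localization is a filtered colimit, hence $t$-exact. For finitely generated projectives $\Pi,\Pi'$, put
$$M^j(\Pi',\Pi)=\operatorname{Ext}^j(i_{b'\sharp}\Pi',T_Vi_{b!}\Pi).$$
Let $a_\varphi(V)$ be the supremum of those $j$ for which $\varphi$ lies in the support of one of these modules.

**Lemma 2.2.**

(a) *$T_V(\mathcal C_\varphi^{\le0})\subset\mathcal C^{\le a_\varphi(V)}$.*

(b) *Suppose $i_{b!}Y\in\mathcal C_\varphi^{\le0}$ and $H^j(i_{b'}^*T_Vi_{b!}Y)\ne0$. Then $H^{j'}(i_{b'}^*T_Vi_{b!}\rho)\neq0$ for some $j'\ge j$ and some standard object $i_{b!}\rho$ with parameter $\varphi$. In particular, $a_\varphi(V)$ can be computed on standard objects.*

(c) *The value of $a_\varphi(V)$ for $\omega_\ell$ is at most its value for $\omega_{\rm num}$.*

*Proof.* The localizations of the $i_{b!}\Pi$ generate $\mathcal C_\varphi^{\le0}$, which gives (a).

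In (b), the same reasoning shows that $\varphi\in\operatorname{Supp}M^{j'}(\Pi',\Pi)$ for some $j'\ge j$, with the given $b,b'$. Take $j'$ maximal for this pair of projectives. By Nakayama's lemma, the group stays nonzero after tensoring $\Pi$ with the Koszul complex on generators of $\mathfrak m_\varphi$. That tensor product lies in degrees $\le0$ and has cohomology of finite length with parameter $\varphi$. This proves (b).

For (c), note that $(i_{b'}^*T_Vi_{b!}\rho)^K$ is the realization of a motive over $k$, which is compact by admissibility. Apply (b) and Lemma 2.1(b). ∎

By adjunction, Theorem A follows if $a_\varphi(V)\le0$ for all $V$. **From now on $\omega=\omega_{\rm num}$.**

**Lemma 2.3.** *We have $a_\varphi(V)<\infty$.*

*Proof.* By (F2), we may use unnormalized stalks and extensions by zero. We must bound the top degree of
$$N=(i_{b'}^*T_Vi_{b!}\,\text{c-Ind}_K^{G_b(E)}\Lambda)^{K'}$$
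independently of $b,b',K,K'$.

Choose a finite extension $E'/E$ that splits $G$ and whose inertia acts unipotently on $N$. The homology of $\operatorname{Spd}\breve E'$ with coefficients in $N$ is its inertia homology. It has the same top degree as $N$.

Over $\operatorname{Spd}\breve E'$, the kernel $S_V$ is a finite extension of shifts and twists of constant sheaves on Schubert cells, extended by zero. The shifts depend only on $V$. A cell gives a smooth correspondence $(h_1,h_2)$. Up to a fixed shift and twist, its operator is $h_{2\natural}h_1^*$, where $\natural$ denotes relative homology.

The object $i_{b!}\,\text{c-Ind}_K\Lambda$ is the cone of the map between the relative homologies of the smooth charts $\mathcal M_{b,K}^\circ\subset\mathcal M_{b,K}$ of $\mathrm{Bun}_G$ [Ha2, §1.1]. By base change, each cell therefore contributes the cone of a map between the homologies of two smooth stacks. Homology is dual to cohomology, so these lie in $D^{\le0}$ by Lemma 2.1(c). ∎

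## 3. The commutator relation

Let $\mathfrak g=\operatorname{Lie}\hat G_{\rm der}$. Let $\Lambda(1)$ be the sheaf on $\mathrm{Div}^1$ in which first Chern classes of line bundles on the untilt take values. It corresponds to the cyclotomic character.

On $\mathrm{Div}^1\times\mathrm{Div}^1$, the line bundle $\mathcal O(y)|_x$ is trivialized off the diagonal $\delta$. Its Chern class is nonzero, since on a geometric fibre it is the fundamental class of the curve [Fa]. As $\mathrm{Div}^1$ is smooth, the localized Chern class gives a purity isomorphism
$$\delta^*\mathcal B\cong\delta^!\mathcal B(1)[2]$$
for ULA sheaves $\mathcal B$. It also identifies the dualizing complex of $\mathrm{Div}^1$ with $\Lambda(1)[2]$.

We work with one leg $x\in\mathrm{Div}^1$ and further legs $y_i$, $i\in I$. We also allow a single further leg in $\mathrm{Div}^1_{E'}$, where $E'/E$ is a Galois extension splitting $G$. Over that base all representations and morphisms of $\hat G$ are available. Let $\delta_i$ be the inclusion of $\{x=y_i\}$.

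A morphism $a:U\otimes V\to V'$, with $U$ placed at the leg $i$, has a Gysin class
$$[a]_i:S_{U\boxtimes V}\to\delta_{i*}S_{U\otimes V}\xrightarrow{a}\delta_{i*}S_{V'}\to S_{1\boxtimes V'}(1)[2].$$

**Lemma 3.1.** *Suppose $Z(\hat G)$ acts trivially on $U$ and $U^{\hat G}=0$. Then*
$$\operatorname{Ext}^j(S_{U\boxtimes V},S_{1\boxtimes V'}(1))=0\qquad(j\le1).$$
*If $|I|=1$, every class in $\operatorname{Ext}^2$ that vanishes off the diagonal equals $[a]$ for a unique $a$.*

*Proof.* The stalk of $S_U$ at the origin lies in degrees $\le-2$. Indeed, its cohomology in degrees $0$ and $-1$ is dual to the geometric Hom and $\operatorname{Ext}^1$ from $S_U$ to the unit. These vanish because $U^{\hat G}=0$ and the Satake category is semisimple.

Off the diagonals the Hecke stack is a product, and $S_V,S_{V'}$ are relatively perverse. So $R\mathrm{Hom}$ there lies in degrees $\ge2$.

Stratify the union of the diagonals by the sets $\delta_i\setminus\bigcup_{i'<i}\delta_{i'}$. By purity, each contributes an $R\mathrm{Hom}$ between relatively perverse sheaves, shifted by $[-2]$. Excision gives both assertions. ∎

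For $e:S_U\to S_1(1)[2]$ at the leg $x$, fusion identifies both $S_U*S_V$ and $S_V*S_U$ with $S_{U\boxtimes V}$. We can therefore form
$$[e,S_V]=e*S_V-S_V*e:\ S_{U\boxtimes V}\to S_{1\boxtimes V}(1)[2].$$

**Proposition 3.2.** *There is a map $e:S_{\mathfrak g}\to S_1(1)[2]$ such that, for all $I$ and $V$,*
$$[e,S_V]=\sum_{i\in I}[\mathrm{act}_i]_i,$$
*where $\mathrm{act}_i:\mathfrak g\otimes V\to V$ is the action through the $i$-th factor.*

*Proof.* **Step 1: the shape of a commutator.** Take any $U$ as in Lemma 3.1 and any $e$. For $|I|=1$, the commutator vanishes off the diagonal, where both convolutions are the external product. So it equals $[a_V]$ for a unique $a_V:U\otimes V\to V$.

By uniqueness, $a_V$ is natural in $V$. The identity
$$[e,S_V*S_{V'}]=[e,S_V]*S_{V'}+S_V*[e,S_{V'}]\tag{3.1}$$
gives $a_{V\otimes V'}=a_V\otimes1+1\otimes a_{V'}$. By Tannaka duality, $a_V$ is the action through an ${}^LG$-equivariant map
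$$\theta_e:U\to\operatorname{Lie}\hat G.$$
Its image lies in $\mathfrak g$, since $U^{\hat G}=0$.

It suffices to find $e$ with $\theta_e$ onto $\mathfrak g$. Composing $e$ with an equivariant section then proves the proposition for $|I|=1$. The general case follows from (3.1), since every $V$ is a summand of a sum of external products.

**Step 2: a characteristic class.** Let $\mathcal F\dashrightarrow\mathcal F'$ be a modification at $x$, and let $z\in\mathrm{Div}^1$ be an auxiliary point. The bundles $\operatorname{ad}\mathcal F|_z$ and $\operatorname{ad}\mathcal F'|_z$ are identified for $z\ne x$. Hence the difference of their classes $2\,\mathrm{ch}_2$ lifts canonically to $H^4_{\{z=x\}}(\Lambda(2))$. By purity this is a class $c\in H^2(\Lambda(1))$ on the local Hecke stack.

Suppose that $G$ is split, that $\mathcal F$ comes from a bundle for a maximal torus, with root line bundles $\mathcal L_\alpha$, and that $\mathcal F'=\mathcal F(\lambda x)$. Expanding $\sum_\alpha c_1(\mathcal L_\alpha)^2$ gives
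$$c=\sum_\alpha\Big(2\langle\alpha,\lambda\rangle\,c_1(\mathcal L_\alpha|_x)+\langle\alpha,\lambda\rangle^2c_1(\mathcal O(x)|_x)\Big).\tag{3.2}$$

Multiplication by $c$ is a map $c_V:S_V\to S_V(1)[2]$. By adjunction it corresponds to a map $e_V:S_{V^*\otimes V}\to S_1(1)[2]$. Let $U$ be the complement of the $\hat G$-invariants in $\mathfrak g^*\otimes\mathfrak g$, and take $e=e_{\mathfrak g}|_U$.

**Step 3: surjectivity.** We may compute $\theta_e$ for the split group $G_{E'}$. Indeed, the two-leg Hecke stacks of $G$ and $G_{E'}$ agree over $(\mathrm{Div}^1_{E'})^2$ away from the graphs of the nontrivial elements of $\mathrm{Gal}(E'/E)$. Lemma 3.1 holds on that open set by the same proof.

So let $G$ be split. Let $\mathfrak a$ be a simple factor of $\mathfrak g$, with highest weight $\lambda$, and write $\mathfrak a^*\otimes\mathfrak a=U_{\mathfrak a}\oplus1$. Then $\theta_e(U_{\mathfrak a})$ is either $\mathfrak a$ or $0$. Suppose it is $0$. By adjunction,
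$$[c_{\mathfrak a},S_{\mathfrak a}]=S_{\mathfrak a}*[c_0,S_{\mathfrak a}],$$
where $c_0\in H^2(\mathrm{Div}^1/L^+G,\Lambda(1))$ comes from the trivial summand.

Pull this equation back along the section
$$(x,y)\mapsto\big(\mathcal F_0\dashrightarrow\mathcal F_0(\lambda x+\lambda y)\big),$$
with $\mathcal F_0$ trivial. The section lies in the open Schubert cell. There the sheaf is invertible and both convolution maps are isomorphisms. By (3.2), the left side becomes
$$\pm2\sum_\alpha\langle\alpha,\lambda\rangle^2\,c_1(\mathcal O(y)|_x)\neq0.$$

The right side becomes the difference of the values of $c_0$ on two bundles. Both are induced from $G_{\rm der}$, since $\lambda$ is a coroot. The difference is zero because
$$H^2(\mathrm{Div}^1/L^+G_{\rm der},\Lambda(1))=H^2(\mathrm{Div}^1,\Lambda(1)).$$
This contradiction proves surjectivity. ∎

## 4. A Leibniz rule

Fix a generic $\varphi$, with centralizer $S_\varphi\subset\hat G$. Choose $g\in R$, supported on one connected component of $Z$, such that $g(\varphi)\ne0$ and $H^2(W_E,\operatorname{ad}\psi)=0$ whenever $g(\psi)\ne0$. This is possible because the locus $H^2\neq0$ is closed, invariant, and disjoint from the closed orbit of $\varphi$.

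Put
$$Z^\circ=\{g\ne0\},\qquad\mathcal O=\mathcal O(Z^\circ),\qquad\mathfrak X=Z^\circ/\hat G,\qquad\mathcal C^\circ=\mathcal C[1/g].$$
The scheme $Z^\circ$ is smooth and affine. The bundles $V\otimes\mathcal O$ are compact projective generators of $\operatorname{QCoh}(\mathfrak X)$. We use the same notation for an object of $\mathcal C$ and its image in $\mathcal C^\circ$.

On $\mathfrak X$ we have
$$\mathcal T:=R\Gamma(W_E,\mathfrak g)=[\mathfrak g\otimes\mathcal O\to\Theta],$$
in degrees $0,1$. Here $\Theta$ is the bundle of $\mathfrak g$-valued cocycles. It is the relative tangent bundle of $Z^\circ\to Z^1(W_E,\hat G/\hat G_{\rm der})$.

For sheaves on $\mathfrak X$, a subscript $\varphi$ denotes the derived fibre. Thus
$$H^0(\mathcal T_\varphi)=\mathfrak s:=\operatorname{Lie}(S_\varphi\cap\hat G_{\rm der}).$$
This Lie algebra is reductive, and it is zero exactly when $\varphi$ is supercuspidal.

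Apply the map $e$ of Proposition 3.2 to $A\in\mathcal C^\circ$, push forward along $\mathrm{Div}^1$, and compose with the trace. This gives a natural transformation of exact functors
$$e_A:\mathcal T\star A\to A.$$
Its restriction along $\Theta[-1]\to\mathcal T$ is a map
$$\kappa_A:\Theta\star A\to A[1].$$

Call $\mathcal E\in\operatorname{Perf}(\mathfrak X)$ *differentiable* if there is a map $\partial:\mathcal T\otimes\mathcal E\to\mathcal E$ with two properties. First,
$$e_{\mathcal E\star A}=\mathcal E\star e_A+\partial\star A\qquad\text{for all }A.\tag{4.1}$$
Second, the induced map $\mathfrak s\otimes H^*(\mathcal E_\varphi)\to H^*(\mathcal E_\varphi)$ is the derivative of the $S_\varphi$-action.

Differentiable complexes are closed under shifts and retracts, by naturality of $e$. They are closed under tensor products, by applying (4.1) twice.

**Lemma 4.1.** *On a connected component of $Z/\hat G$, every map $f$ between the bundles attached to $V_1,V_2\in\operatorname{Rep}\hat G$ has the form*
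$$V_1\xrightarrow{\alpha}V\xrightarrow{\gamma}V\xrightarrow{\beta}V_2,$$
*where $V\in\operatorname{Rep}({}^LG)^I$, $\gamma\in W^I$, and $\alpha,\beta$ are equivariant for the diagonal $\hat G$.*

*Proof.* Enlarging $V_1$, we may assume it extends to ${}^LG$. For suitable $\gamma_1,\dots,\gamma_n\in W$, evaluation is a closed embedding of the component in $({}^LG)^n$. Hence
$$f(\psi)=\lambda\big(U(\psi(\gamma_1),\dots,\psi(\gamma_n))\big)$$
for a representation $U$ of $({}^LG)^n$ and a linear map $\lambda:\operatorname{End}U\to\operatorname{Hom}(V_1,V_2)$. By averaging, $\lambda$ can be chosen $\hat G$-equivariant.

Take $V=U\boxtimes(U^*\otimes V_1)$ and $\gamma=(\gamma_1,\dots,\gamma_n,1)$. Let $\alpha$ be coevaluation, and let $\beta$ be given by $\lambda$. ∎

**Proposition 4.2.** *For every map $f:V_1\otimes\mathcal O\to V_2\otimes\mathcal O$ on $\mathfrak X$, the complex $\operatorname{Cone}(f)$ is differentiable. The map $\partial$ is given by*
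$$z\otimes y\mapsto z\cdot y\quad(z\in\mathfrak g),\qquad v\otimes y\mapsto\pm v(f)y\quad(v\in\Theta,\ y\in V_1).$$
*In particular, each $V\otimes\mathcal O$ is differentiable, with $\partial$ zero on $\Theta[-1]\otimes V$.*

*Proof.* Multiply $f$ by a power of $g$ and factor it as in Lemma 4.1. The factorization is a diagram $\mathbf V$ indexed by the category $\mathcal Q$ obtained by attaching $BW^I$ to the middle vertex of $0\to1\to2$. We need the commutator relation for this whole diagram.

The corresponding diagram of kernels consists of $S_{V_1}\to S_V\to S_{V_2}$ over $\mathrm{Div}^1_{E'}$, together with the extension of its middle term to $(\mathrm{Div}^1)^I$. Both sides of Proposition 3.2 define morphisms between diagrams of this kind.

The space of such morphisms is a finite limit of spaces
$$\operatorname{Map}(S_{\mathfrak g\boxtimes V'},S_{1\boxtimes V''}(1)[2]).$$
These spaces are discrete by Lemma 3.1. The two morphisms agree at each vertex, so they agree as morphisms of diagrams.

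Now apply the kernels to $A$ and integrate over $x$. The Gysin map followed by the trace is the identity. So $[\mathrm{act}_i]_i$ becomes restriction to $x=y_i$ followed by $\mathrm{act}_i$. Restriction to $x=y_i$ is the equivariant evaluation map $\mathrm{ev}:R\Gamma(W_E,\mathfrak g)\to\mathfrak g$. By (F3), we get
$$e_{\mathbf V\star A}-\mathbf V\star e_A=(\mathrm{act}\circ\mathrm{ev})\star A\qquad\text{in }\operatorname{Fun}(\mathcal Q,\mathcal C^\circ).$$

On complexes, $\mathrm{ev}$ is the identity of $\mathfrak g$ in degree $0$. Its equivariance homotopy for $w\in W$ evaluates a cocycle at $w$. The homotopy attached to $\gamma$ is therefore the derivative of the matrix by which $\gamma$ acts on $V$. The homotopy attached to $\beta\gamma\alpha$ is then $v\mapsto v(f)$. Taking cones proves the proposition. ∎

For compact $A\in\mathcal C^\circ$ and any $B\in\mathcal C^\circ$, let $\mathcal H(A,B)\in\operatorname{QCoh}(\mathfrak X)$ be the internal Hom. It satisfies
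$$R\Gamma(\mathfrak X,\mathcal H(A,B)\otimes\mathcal E)=R\mathrm{Hom}(A,\mathcal E\star B)$$
for perfect $\mathcal E$, and it has associative composition maps. View $e_A$ as a map $\mathcal T\to\mathcal H(A,A)$.

Let $\mathcal E$ be differentiable and $m:\mathcal E\to\mathcal H(A,B)[j]$. Naturality of $e$ and (4.1) give
$$e_B\cdot m-m\cdot e_A=m\circ\partial.\tag{4.2}$$

**Lemma 4.3.** *Let $\Theta'\to\Theta$ be a map of vector bundles on $\mathfrak X$ on which $\kappa_A$ and $\kappa_B$ vanish. Let $m\in\operatorname{Ext}^j(A,B)$. Let $f:U\otimes\mathcal O\to\mathcal O$ be an equivariant map whose image kills $m$ in $H^j\mathcal H(A,B)$. Then there is an equivariant map $r:\Theta'\to H^j\mathcal H(A,B)$ with*
$$v(f(u))\,m=f(u)\,r(v)\qquad(u\in U,\ v\in\Theta').$$

*Proof.* Extend $m$ to $\mathcal E=\operatorname{Cone}(f)$ and restrict (4.2) to $\Theta'[-1]\otimes\mathcal E$. The left side is zero. By Proposition 4.2, the map $(v,u)\mapsto v(f(u))m$ therefore vanishes after composition with $\Theta'\otimes\mathcal E[-1]\to\Theta'\otimes U$. So it factors through $1\otimes f:\Theta'\otimes U\to\Theta'$. ∎

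## 5. Three consequences

### 5.1 Moving to bounded parameters

**Proposition 5.1.** *For generic $\varphi$, there is a bounded parameter $\varphi'$ with $a_\varphi(V)\le a_{\varphi'}(V)$.*

*Proof.* Some power $\varphi(\mathrm{Fr})^n$ lies in the centre of $S_\varphi$. Write its hyperbolic part as $\exp n(\xi_0+\xi)$, with $\xi_0$ central in $\operatorname{Lie}\hat G$ and $\xi\in\mathfrak s^{S_\varphi}$. Put
$$\varphi_t(w)=\varphi(w)\exp(-t\deg(w)\,\xi)\qquad(t\in\mathbb C).$$
Then $\varphi_1$ is a central unramified twist of a bounded parameter $\varphi'$. By (F5), it suffices to show that if $\varphi$ lies in the support of $M=M^j(\Pi',\Pi)$, then so does $\varphi_1$.

Let $v$ be a $\hat G$-invariant section of $\Theta$. Then $\kappa_A(v)$ lies in $\operatorname{Ext}^1(A,A)$. This group is zero for $A=i_{b'\sharp}\Pi'$ and for $A=i_{b!}\Pi$, by full faithfulness and projectivity. By (4.1), $\kappa(v)$ also vanishes on $T_Vi_{b!}\Pi$.

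If $f\in R[1/g]$ kills $M[1/g]$, Lemma 4.3 gives $v(f)M[1/g]\subset fM[1/g]=0$. So the annihilator $J$ of $M[1/g]$ is stable under all such $v$.

Let $Y$ be the $S_\varphi$-fixed locus in the fibre through $\varphi$ of $Z\to Z^1(W_E,\hat G/\hat G_{\rm der})$. It is smooth at $\varphi$, with tangent space $\Theta_\varphi^{S_\varphi}$. Invariant sections of $\Theta$ are tangent to $Y$. They span its tangent space at $\varphi$, because the orbit of $\varphi$ is closed and $\hat G$ is reductive.

Hence $J\mathcal O_{Y,\varphi}$ is a proper ideal stable under all derivations. In characteristic zero it must be zero. The support of $M$ therefore contains the image of the irreducible component of $Y$ through $\varphi$. That component contains every $\varphi_t$. ∎

### 5.2 Supercuspidal representations

**Proposition 5.2.** *Let $G$ be semisimple, let $\sigma$ be an irreducible supercuspidal representation with generic parameter $\varphi$, and put $A=i_{1!}\sigma$. Assume one of the following:*

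1. *Every $T_VA$ is supported on the semistable locus.*
2. *Every $T_VA$ lies in $\mathcal C^{\le0}$.*

*Then $\varphi$ is supercuspidal.*

*Proof.* We first show $\kappa_A=0$. The representation $\sigma$ is both projective and injective. The bundles $\Theta$ and $\Theta^\vee$ are summands of bundles $V\otimes\mathcal O$.

In case 2, $\kappa_A$ lies in $\operatorname{Hom}(\sigma,H^1i_1^*(\Theta^\vee\star A))=0$.

In case 1, $\kappa_A$ amounts to a map to $\sigma[1]$ in $D(G(E))$. If it is nonzero, it is a split epimorphism. Then so are all its iterates $\Theta^{\otimes n}\star A\to A[n]$.

On the other hand, (4.2) for vector bundles shows that the elements $\kappa_A(v)$ are graded central in $H^*\mathcal H(A,A)$. They have degree $1$, so they anticommute. The iterates therefore vanish for $n>\operatorname{rank}\Theta$. Thus $\kappa_A=0$ in this case too.

Let $J=\ker(\mathcal O\to H^0\mathcal H(A,A))$. Apply Lemma 4.3 with $m=1$, $\Theta'=\Theta$, and $f$ having image $J$. It shows that $J$ is stable under all vector fields on $Z^\circ$. So its zero set is a nonempty union of connected components of $Z^\circ$.

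Since $\mathfrak m_\varphi\subset J$, every point of this zero set has semisimplification $\varphi$. The set is closed and invariant, so it contains $\varphi$, and hence a neighbourhood of $\varphi$.

If $\mathfrak s\ne0$, choose a nontrivial cocharacter $\lambda$ of $S_\varphi$. The parameters $w\mapsto\varphi(w)\lambda(t)^{\deg w}$ form a curve through $\varphi$ with varying Frobenius eigenvalues. This is a contradiction. ∎

### 5.3 Harish-Chandra bimodules

Let $I\subset\mathcal O$ be the ideal of the closed orbit of $\varphi$.

**Proposition 5.3.** *For compact $A,B\in\mathcal C^\circ$, the complex $\mathcal H(A,B)_\varphi$ is bounded.*

*Proof.* Replacing both objects by their sum, assume $A=B$. Put $H=H^*(\mathcal H(A,A)_\varphi)$. This is a graded algebra with an algebraic action of $S_\varphi$.

For $U\in\operatorname{Rep}S_\varphi$, let $\widetilde U$ be the corresponding coherent sheaf on the closed orbit. It is perfect on $\mathfrak X$, and
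$$(H\otimes U)^{S_\varphi}=\operatorname{Ext}^*(A,\widetilde U\star A).$$
The right side is finite over $R[1/g]$ and killed by $\mathfrak m_\varphi$. Hence
$$\text{each $S_\varphi$-type has finite total multiplicity in $H$.}\tag{5.1}$$

The fibre of $e_A$ gives an equivariant map $\mu:\mathfrak s\to H^0$. We claim that
$$\mu(z)h-h\mu(z)=z\cdot h\qquad(z\in\mathfrak s,\ h\in H).\tag{5.2}$$

Choose $f:U\otimes\mathcal O\to\mathcal O$ with image $I$, now with $U\in\operatorname{Rep}\hat G$. Its Koszul complex is $K=\operatorname{Sym}^{\dim U}\operatorname{Cone}(f)$. The dual $K^\vee$ is a retract of a tensor power of $\operatorname{Cone}(f^\vee)[-1]$. So every $V\otimes K^\vee$ is differentiable.

The orbit is regularly embedded, so $K\to\mathcal O/I$ has a non-equivariant section near $\varphi$. The cohomology sheaves of $\mathcal H(A,A)\otimes^L\mathcal O/I$ are equivariant on the orbit, hence flat over it. Together these facts show that
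$$H^*(Z^\circ,\mathcal H(A,A)\otimes K)\to H$$
is surjective.

Thus every $h\in H^j$ lies in the image, on fibres, of an equivariant map $V\otimes K^\vee\to\mathcal H(A,A)[j]$. The fibre of (4.2) now gives (5.2).

By (5.2) and equivariance, $\mu$ is a homomorphism of Lie algebras. So each $H^j$ is a $U(\mathfrak s)$-bimodule whose adjoint action integrates to $S=(S_\varphi\cap\hat G_{\rm der})^\circ$.

The centre $Z(\mathfrak s)$ of $U(\mathfrak s)$ is finite over its $S_\varphi$-invariants. These map into $(H^0)^{S_\varphi}$, which is finite-dimensional. Hence a single ideal of finite codimension in $Z(\mathfrak s)$ kills every $H^j$ on both sides.

By Harish-Chandra's theorem, there are only finitely many irreducible $(\mathfrak s\oplus\mathfrak s,S)$-modules with a given infinitesimal character [Wa, §5.5]. Each nonzero $H^j$ has an irreducible subquotient. It therefore contains an $S$-type from a fixed finite set.

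By (F2), the group $Z(\hat G)^{W_E}$ acts on $H$ through finitely many characters. The subgroup $S\cdot Z(\hat G)^{W_E}$ has finite index in $S_\varphi$. So each nonzero $H^j$ contains an $S_\varphi$-type from a fixed finite set. By (5.1), only finitely many $H^j$ are nonzero. ∎

## 6. A bound independent of $V$

In this section and the next, assume that **$G$ is quasi-split and Theorem C holds for all groups of smaller semisimple rank.**

**Proposition 6.1.** *Let $A$ be compact, and let $\Delta$ be a standard object with generic parameter $\varphi$. There is an integer $c$ such that $\operatorname{Ext}^j(A,T_V\Delta)=0$ for all $j>c$ and all $V$.*

Equivalently, $\mathcal H(A,\Delta)$ is bounded above. Proposition 5.3 bounds its fibre at $\varphi$. We use constant terms to show that this fibre controls the whole complex.

Let $P=MN$ be a parabolic subgroup, with maps
$$\mathrm{Bun}_G\xleftarrow{\mathsf p}\mathrm{Bun}_P\xrightarrow{\mathsf q}\mathrm{Bun}_M.$$
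Put $\mathrm{CT}=\mathsf q_!\mathsf p^*$. Let $\mathrm{CT}^n$ be its part on the components where the bundle attached to $\operatorname{Lie}N$ has degree $n$. Degrees of subbundles of a fixed bundle are bounded above, so $\mathrm{CT}^n\Delta=0$ for $n\gg0$.

**Lemma 6.2.** *For $V\in\operatorname{Rep}({}^LG)^I$ and $X\in\mathcal C$, the sheaf $\mathrm{CT}(T_VX)$ has an increasing filtration, finite on each component of $\mathrm{Bun}_M$, with*
$$\operatorname{gr}_n\cong T^M_{\eta^*V}(\mathrm{CT}^nX)$$
*up to a shift depending only on $n$ and the component. Here $\eta:{}^LM\to{}^LG$ is the standard embedding, twisted by an unramified cocycle with values in $Z(\hat M)$. The filtration and these isomorphisms are compatible with $W^I$, fusion and $\hat G$-equivariant maps.*

*Proof.* By base change, $\mathrm{CT}(T_VX)$ is the $!$-pushforward of $X\otimes S_V$ from the stack of modifications $\mathcal F\dashrightarrow\mathcal F'$ together with a $P$-reduction of $\mathcal F'$.

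At each geometric point, saturation gives a $P$-reduction of $\mathcal F$. Let $n$ be its degree. By the closure relations for semi-infinite orbits [FS, §VI.3], the loci $\{n\le n_0\}$ are open. The stratum of degree $n$ is the stack of modifications $\mathcal F_P\dashrightarrow\mathcal F'_P$ with $\mathcal F_P$ of degree $n$. Excision gives the filtration.

On a stratum, first push forward along the map that remembers $\mathcal F_P$ and $\mathcal F_M\dashrightarrow\mathcal F'_M$. This map is a twisted form of $\mathrm{Gr}_P\to\mathrm{Gr}_M$. By (F6), it takes $S_V$ to $S_{\eta^*V}$, shifted by the change of degree. Base change and the projection formula then give the stated graded piece.

Every step is functorial in the kernel and commutes with base change in the legs. This gives the compatibilities. ∎

Each Bernstein block of $G_b(E)$ has a projective generator $\Pi=\operatorname{Ind}\tilde\sigma$. Here $\tilde\sigma$ is the universal unramified twist of an irreducible supercuspidal representation $\sigma$ of a Levi subgroup. Call $\Pi$ *good* if $\sigma$ has supercuspidal parameter.

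**Lemma 6.3.** *If $\Pi$ is good, then $\mathcal H=\mathcal H(i_{b\sharp}\Pi,\Delta)$ is bounded above.*

*Proof.* **Step 1: constant terms compute $\mathcal H$.** As $G$ is quasi-split, the Levi subgroup carrying $\sigma$ is $M_{b_M}$, for a Levi subgroup $M\subset G$ and a basic $b_M\in B(M)$ mapping to $b$. Choose $P=MN$ so that the bundle attached to $\operatorname{Lie}N$ has slopes $\ge0$, and its slope-zero part is opposite to the parabolic defining $\Pi$.

The fibre of $\mathsf q$ at $b_M$ is then the classifying stack of the group of sections of $N$. So the stalk of $\mathrm{CT}\,X$ at $b_M$ is the corresponding Jacquet module of $i_b^*X$, up to a shift and a character. Absorb the character into $\sigma$. Bernstein's second adjointness gives, up to a fixed shift,
$$R\mathrm{Hom}(i_{b\sharp}\Pi,X)=R\mathrm{Hom}(i_{b_M\sharp}\tilde\sigma,\mathrm{CT}\,X).$$

**Step 2: separatedness.** Let $\mathcal M=H^j\mathcal H$. We claim that, for each $V$,
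$$(I^m\mathcal M\otimes V)^{\hat G}=0\qquad(m\gg0).\tag{6.1}$$

Lemma 6.2 filters each group $(\mathcal M\otimes V)^{\hat G}$. By Lemma 4.1, every map of vector bundles on $Z/\hat G$ preserves these filtrations. On graded pieces it acts through its pullback along the affine morphism $\eta:Z_M/\hat M\to Z/\hat G$, where $Z_M$ is the space of parameters for $M$.

We thus get equivariant submodules $F_n\mathcal M$ with three properties:

- $F_n\mathcal M=\mathcal M$ for $n\gg0$.
- For each $V$, $(F_n\mathcal M\otimes V)^{\hat G}=0$ for $n\ll0$.
- $\operatorname{gr}_n\mathcal M$ is a subquotient of $\eta_*\mathcal N_n$, where $\mathcal N_n$ is the cohomology of the internal Hom from $i_{b_M\sharp}\tilde\sigma$ to $\mathrm{CT}^n\Delta$.

For the trivial representation, the filtration has one step on each component. The same compatibility then shows that $\eta^*f$ acts on $\mathrm{CT}^n\Delta$ as $\mathrm{CT}^n(f)$, for $f\in R$. So $\eta^*\mathfrak m_\varphi$ kills $\mathcal N_n$. The excursion operators of $M$ that kill $\tilde\sigma$ also kill $\mathcal N_n$.

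These two ideals cut out a subscheme of $Z_M$ of finite type. Since $\Pi$ is good, its points $\psi$ are supercuspidal. Thus each $\eta\circ\psi$ is semisimple, and is therefore conjugate to $\varphi$.

It follows that a power of $I$ kills $\eta_*\mathcal N_n$, and hence $\operatorname{gr}_n\mathcal M$. With the first two properties, this proves (6.1).

**Step 3: completion.** For $X\in\operatorname{QCoh}(\mathfrak X)$, put
$$X^\wedge=R\varprojlim_m X\otimes^L\mathcal O/I^m.$$
Limits here are computed on isotypic components. Since $Z^\circ$ is smooth, this functor commutes with limits and has amplitude in $[-\dim Z^\circ,1]$. By Artin–Rees, it fixes modules killed by a power of $I$.

By (6.1), $\mathcal M=R\varprojlim\mathcal M/I^m\mathcal M$, so $\mathcal M=\mathcal M^\wedge$. This holds for every cohomology module of $\mathcal H$. Finite amplitude then gives $\mathcal H=\mathcal H^\wedge$.

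By Proposition 5.3, $\mathcal H\otimes^L\mathcal O/I\in D^{\le c}$ for some $c$. Each $I^m/I^{m+1}$ is a vector bundle on the orbit, so $\mathcal H\otimes^L\mathcal O/I^m\in D^{\le c}$ for all $m$. Hence $\mathcal H\in D^{\le c+1}$. ∎

**Lemma 6.4.** *The objects $T_Vi_{b\sharp}\Pi$, with $\Pi$ good, generate $\mathcal C^\circ$.*

*Proof.* Let $X\in\mathcal C^\circ$ be right orthogonal to them. Consider a block in which some $T_VX$ has a nonzero stalk. Its generator $\Pi=\operatorname{Ind}\tilde\sigma$ is not good.

The function $g$ acts invertibly on this stalk, so it is nonzero on some irreducible representation in the block. Hence some unramified twist of $\sigma$ has generic parameter. If $M\ne G$, Theorem C for $M_{b_M}$ would make $\Pi$ good. So $M=G$.

Thus every $T_VX$ is supported on the semistable locus and has supercuspidal stalks.

Suppose $X\ne0$, and choose such a block and $\sigma$ for $X$ itself. Pull back to $\mathrm{Bun}_{G'}$, where $G'=(G_b)_{\rm der}$. Supercuspidal representations of $G'(E)$ are semisimple and projective. So the pullback has a summand that is a shift of $i_{1!}\sigma'$, with $\sigma'$ a constituent of $\sigma|_{G'(E)}$.

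By (F5), $\sigma'$ satisfies hypothesis 1 of Proposition 5.2. Its parameter is therefore supercuspidal, and so is that of $\sigma$. This makes $\Pi$ good, a contradiction. ∎

*Proof of Proposition 6.1.* The compact objects $A\in\mathcal C^\circ$ for which $\mathcal H(A,\Delta)$ is bounded above form a thick subcategory. It is stable under Hecke operators, since $\mathcal H(T_VA,\Delta)=V^*\otimes\mathcal H(A,\Delta)$. By Lemmas 6.3 and 6.4, it contains a set of compact generators. It therefore contains every compact object. ∎

## 7. Hermitian duality

**Proposition 7.1.** *If $\varphi$ is bounded, then $a_\varphi(V)\le0$ for all $V$.*

*Proof.* By Lemma 2.1(a), complex conjugation induces a semilinear autoequivalence $X\mapsto\overline X$ of $\mathcal C$, compatible with the six operations. It commutes with $T_V$, because the Satake sheaves are defined over $\mathbb R$. Put
$$X^\dagger=\overline{\mathbb DX}.$$
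On admissible objects, this is a duality that reverses the $t$-structure and commutes with $T_V$.

Let $\Delta=i_{b!}\rho$ be a standard object with parameter $\varphi$. By (F4), the supercuspidal support of $\rho$ has unitary central character. So $\rho$ is a summand of a unitarily induced representation, and $\overline\rho^\vee\cong\rho$.

Let $L=i_{b!*}\rho$ be the intermediate extension. It is a simple admissible perverse sheaf in $\mathcal C_\varphi$, supported on the closure of $b$. Away from $b$, its stalks lie in $D^{\le-1}$ and its costalks in $D^{\ge1}$. These conditions and the stalk $\rho$ characterize it, so
$$L^\dagger\cong L.$$

Replace $V$ by $V\oplus V^*$, so that $V$ is self-dual. Suppose $a=a_\varphi(V)>0$. It is finite by Lemma 2.3.

**Step 1: some such $L$ has ${}^pH^a(T_VL)\ne0$.** By Lemma 2.2(b), there are $b'$ and $\Delta=i_{b!}\rho$ with $H^a(i_{b'}^*T_V\Delta)\neq0$. For fixed $b'$, only finitely many $b$ occur. Choose one that is maximal for specialization.

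The fibre $F$ of $\Delta\to L$ lies in $\mathcal C_\varphi^{\le0}$ and is supported on proper specializations of $b$. By maximality and Lemma 2.2(b), $H^a(i_{b'}^*T_VF)=0$. Hence $H^a(i_{b'}^*T_VL)\ne0$. Fix this $\Delta$ and $L$.

**Step 2: there is a nonzero map $u:T_VL\to L'[-a]$, with $L'$ another such intermediate extension.** The groups $H^a(i_{b'}^*T_VL)$ are quotients of $H^a(i_{b'}^*T_V\Delta)$. So they have finite length and vanish for almost all $b'$.

Choose $b'$ maximal among those where the group is nonzero, and choose an irreducible quotient $\rho'$. Adjunction gives a nonzero map $T_VL\to i_{b'*}\rho'[-a]$.

Put $L'=i_{b'!*}\rho'$. The cone of $L'\to i_{b'*}\rho'$ lies in $\mathcal C^{\ge0}$ and is supported on proper specializations of $b'$. On those strata, $T_VL$ has stalks in degrees $\le a-1$. So the map lifts to $L'[-a]$.

**Step 3: doubling.** The object $T_VL$ is self-dual for $\dagger$, so it lies in perverse degrees $[-a,a]$. As $L'$ is simple, $u$ is surjective on ${}^pH^a$. Its dual $u^\dagger:L'[a]\to T_VL$ is injective on ${}^pH^{-a}$. Hence the composite
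$$T_VL\xrightarrow{u}L'[-a]\xrightarrow{u^\dagger}T_VL[-2a]$$
is nonzero. By adjunction, we get a nonzero map
$$T_{V\otimes V}L\to L[-2a].$$

We also have $a_\varphi(V\otimes V)\le2a$ by Lemma 2.2(a). So equality holds, and $L$ is a quotient of ${}^pH^{2a}(T_{V\otimes V}L)$. Steps 2 and 3 now apply to $V\otimes V$ and the same $L$.

Put $V_n=V^{\otimes2^n}$. By induction, for $n\ge1$ the sheaf $L$ is a quotient of the top cohomology ${}^pH^{2^na}(T_{V_n}L)$, and hence of ${}^pH^{2^na}(T_{V_n}\Delta)$. Composing with $L\to i_{b*}\rho$ shows that $\rho$ is a quotient of $H^{2^na}(i_b^*T_{V_n}\Delta)$.

For a finitely generated projective $\Pi$ surjecting onto $\rho$, we obtain
$$\operatorname{Ext}^{2^na}(i_{b\sharp}\Pi,T_{V_n}\Delta)\ne0\qquad\text{for all }n\ge1.$$
This contradicts Proposition 6.1. ∎

## 8. Proofs of the theorems

**Theorems A and C.** We prove by induction on the semisimple rank that $a_\varphi(V)\le0$ for generic $\varphi$, and that Theorem C holds. For tori, the hypothesis of §6 on smaller ranks is empty.

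For quasi-split $G$, the inequality follows from Propositions 5.1 and 7.1. If $G$ has connected centre, it is an extended pure inner form of a quasi-split group, and (F5) gives the inequality for $G$.

In general, embed $G$ in a group $\widetilde G$ with connected centre and the same derived group. Each standard object for $G$ is a summand of the pullback of a standard object for $\widetilde G$. Genericity depends only on the action on $\mathfrak g$, so it holds for both objects or for neither. Pullback is right $t$-exact and commutes with $T_V$. Lemma 2.2(b) gives the inequality for $G$.

Now let $\sigma$ be supercuspidal with generic parameter. A constituent of its restriction to $G_{\rm der}(E)$ satisfies hypothesis 2 of Proposition 5.2. Thus $\mathfrak s=0$, and the parameter of $\sigma$ is supercuspidal. The converse in Theorem C is compatibility with parabolic induction. This completes the induction.

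By Lemma 2.2(c), the inequality $a_\varphi(V)\le0$ also holds for the $\ell$-adic realization. So every $T_V$ is right $t$-exact on $D(\mathrm{Bun}_G,\Lambda)_\varphi$. It is also left $t$-exact, being right adjoint to $T_{V^*}$. ∎

**Theorem B.** By [FS, §IX.3],
$$H^j_K=H^j\big(i_b^*T_Vi_{1!}\,\text{c-Ind}_K^{G(E)}\Lambda\big),$$
where $V$ is $V_\mu$ or its dual, depending on conventions. By Theorem A, the localization at any generic $\varphi$ vanishes for $j>0$. This is assertion 1.

Let $\varphi$ be supercuspidal. By (F4), objects of $D(\mathrm{Bun}_G,\Lambda)_\varphi$ have zero stalks and costalks on non-basic strata. The perverse $t$-structure on this category is therefore the ordinary one on the basic strata. Theorem A gives $(H^j_K)_\varphi=0$ for $j\ne0$.

Finally, $R\Gamma(G,b,\mu)[\rho]$ has the form $i_1^*T_Vi_{b*}\rho$ [HKW, §6.4]. If $\rho$ has parameter $\varphi$, it lies in degree $0$ for the same reason. ∎
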